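# The nonlinear quantum Boltzmann equation with the exact cross section: a derivation for all times and generic dispersion relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ quantum particles in a periodic box of side $L$, interacting through a fixed short-range potential of arbitrary strength. The kinetic energy is $|p|^2/2+\eta(p)$, where $\eta$ is small, smooth, independent of $N$ and $L$, and generic with respect to a Gaussian measure. We let $L\to\infty$ and then $N\to\infty$. We prove that, at every kinetic time, the momentum distribution converges to the solution of the homogeneous nonlinear Boltzmann equation whose kernel is given by the full two-body scattering matrix. The theorem concerns the complete unitary evolution and assumes no a priori bound on it. It does not cover the case $\eta=0$, nor the scaling in which the mean free path is comparable to the box.

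## 1. Introduction.

A dilute gas is expected to obey the Boltzmann equation, whether its particles follow Newton's or Schrödinger's law. In the classical case this is a theorem, due to Lanford [L] for short times and to Deng, Hani and Ma [DHM] for as long as the solution stays regular. Much less is known in the quantum case. Benedetto, Castella, Esposito and Pulvirenti [BCEP1] selected a subseries of the perturbative expansion of the $N$-body dynamics and proved its convergence, for short times, in the weak-coupling limit. They left open the control of the other terms. They also predicted that, at low density, the full scattering matrix should replace the Born approximation.

Applications ask for more than an expansion of this kind can give. Collisions between atoms, or between carriers in a band, need not be weak, and relaxation takes many mean free times. One would therefore like a derivation which treats the whole dynamics, is not perturbative in the potential, and is not restricted to short times.

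In this paper we give such a derivation for a spatially homogeneous gas whose mean free path is much longer than the box, and for a generic dispersion relation. The Hamiltonian is time independent and translation invariant. The main result is Theorem 3.1. Its proof shows that the two-body energy levels become Poisson distributed, and then uses an exact averaging identity for such levels in place of remainder estimates. Section 2 explains the mechanism, and earlier work is discussed at the end of Section 3. We now describe the model.

We set $\hbar=1$ and measure time in units of $\tau=L^3/N$. The evolution is $U(t)=e^{-itH}$, where

$$H=H_0+\sum_{i<j}V_{ij},\qquad H_0=\tau\sum_{j=1}^N\omega(-i\nabla_j),\qquad V_{ij}=\tau\sum_{y\in\mathbb Z^3}\phi(x_i-x_j+Ly).\tag{1.1}$$

We make two assumptions.

**(H1)** The potential $\phi\in C_c^\infty(\mathbb R^3)$ is real and even, and $-\Delta+\phi$ has neither an eigenvalue nor a resonance at zero. Every $\phi\ge0$ satisfies the last condition.

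**(H2)** The dispersion relation is $\omega(p)=|p|^2/2+\eta(p)$. The function $\eta$ is drawn once from a centered Gaussian measure on $C_0^8(\mathbb R^3)$, whose norm we write $\|\eta\|$. The Cameron–Martin space of this measure contains the compactly supported functions of Gevrey class 2.

An example with $C^\infty$ samples is

$$\eta(p)=\operatorname{Re}\sum_{y,x\in\mathbb Z^3}g_{y,x}\,e^{-|y|-|x|^{1/3}}\,\psi(p-y)\,e^{ix\cdot p}.$$

Here the $g_{y,x}$ are independent standard complex Gaussians, and the $\psi(\cdot-y)$ form a Gevrey partition of unity with $\psi$ supported in $(-1,1)^3$.

As in [BCEP1], the particles obey Maxwell–Boltzmann statistics and the initial Wigner function is factorized. We take it independent of the positions. The initial state is then a mixture of plane waves $|P\rangle$, $P=(p_1,\dots,p_N)\in\mathbb R^{3N}$, with a probability density $f_0^{\otimes N}$. Put $\Lambda=(2\pi/L)\mathbb Z^3$. The vector $|P\rangle$ evolves in $\ell^2(P+\Lambda^N)$, and the law of the momenta at time $t$ is

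$$F_t^{N,L}(\varphi)=\int dP\,f_0^{\otimes N}(P)\sum_{P'\in P+\Lambda^N}|\langle P'|U(t)|P\rangle|^2\,\varphi(P').\tag{1.2}$$

With $\varepsilon=1/L$, this is the low-density model on the unit torus, with mean free path of order $1/(N\varepsilon^2)$. The Boltzmann–Grad scaling keeps this length fixed. In our limit it diverges.

It remains to define the collision kernel. For a pair of momenta $a=(p_1,p_2)$, put

$$\mathcal E_a(p)=\omega(p)+\omega(p_1+p_2-p)-\omega(p_1)-\omega(p_2),\qquad \mu_a(dp)=\delta(\mathcal E_a(p))\frac{dp}{(2\pi)^3},$$

with $\mu_a=0$ if $p_1=p_2$. Let $B$ be a ball containing the support of $\phi$, and let $e_p\in L^2(B)$ be the function $e^{ip\cdot x}$. The outgoing Green function and the scattering operator on $L^2(B)$ are

$$G_a=\int\frac{dp}{(2\pi)^3}\frac{|e_p\rangle\langle e_p|}{i0-\mathcal E_a(p)},\qquad T_a=\phi\,(1-G_a\phi)^{-1}.\tag{1.3}$$

They depend on $a$ only through its total momentum and energy. We write $T_a(p,p')=\langle e_p,T_ae_{p'}\rangle$ and set

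$$\sigma_a(dp)=2\pi\,|T_a(p,p_1)|^2\,\mu_a(dp).\tag{1.4}$$

For $\eta=0$, this is $|p_1-p_2|$ times the exact quantum differential cross section.

## 2. Heuristic considerations.

Nothing in this section is used in the proof.

The interaction couples a pair $a$ to the states $(p,p_1+p_2-p)$, $p\in p_1+\Lambda$, with matrix elements $\hat\phi/N$. The energy of such a state, relative to $a$, is $\Omega=\tau\mathcal E_a(p)$. A count of lattice points shows that the points $(p,\Omega)$ have density $N\mu_a(dp)\,d\Omega$. Thus, on our time scale, the two-body spectrum remains discrete as $L\to\infty$. For generic $\omega$ it should look like a Poisson process. At fixed $N$ the limit is then a quantum motion on a random graph, and not yet a Markov process.

The golden rule assigns a rate of order $1/N$ to each pair, hence a rate of order one to each particle. Each collision carries a relative error of order $1/N$, and there are of order $N$ collisions. For this reason we do not try to approximate the whole state. We follow $k$ tagged particles and treat the motion of the others as an unknown unitary evolution.

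The main tool is the following identity. If $\Omega$ has a Cauchy distribution of scale $A$, then the mean of $e^{-i\Omega s}$ is $e^{-As}$ for $s\ge0$. Averaging an amplitude over the energy of a level is therefore the same as damping that level. A Poisson process is a limit of many independent Cauchy points of large scale. Averaging over all of them produces the outgoing Green function $G_a$, and so sums the Born series exactly.

This computes mean amplitudes, while we need probabilities. By Jensen's inequality, however, the squared modulus of a conditional mean amplitude is a lower bound for a probability. We condition on the levels actually used by the tagged particles and average over their other levels. The resulting lower bounds are those of a jump process with kernel $\sigma_a$, and they add up to $1-O(1/N)$. The true probabilities add up to one, so the lower bounds are asymptotically exact. No smallness of the time or of the potential enters this argument.

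## 3. Convergence.

We write $\|\cdot\|_{TV}$ for the total variation norm.

**Theorem 3.1.** *Assume (H1) and (H2). There is $\delta>0$, depending only on $\phi$, with the following property. Let $\mathbb E$ be the expectation over $\eta$ conditioned on $\|\eta\|<\delta$. Let $f_0$ be any probability density, and let $f_t=f_t^\eta$ be the solution, with datum $f_0$, of the Boltzmann equation*

$$\frac d{dt}\int\varphi\,df_t=\iint f_t(dp_1)f_t(dp_2)\int\sigma_{(p_1,p_2)}(dp)\,[\varphi(p)-\varphi(p_1)].\tag{3.1}$$

*Then the following hold for every $t\ge0$.*

*(i) For each $N$ there is a symmetric probability measure $F_t^N$, depending on $\eta$, such that*

$$\lim_{L\to\infty}\mathbb E\big[\Phi(\eta)F_t^{N,L}(\varphi)\big]=\mathbb E\big[\Phi(\eta)F_t^N(\varphi)\big]$$

*for all bounded measurable $\Phi$ and bounded continuous $\varphi$.*

*(ii) For each $k$, the $k$-particle marginals satisfy*

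$$\lim_{N\to\infty}\ \sup_{s\le t}\ \mathbb E\,\|F^N_{s,k}-f_s^{\otimes k}\|_{TV}=0.$$

*(iii) For each bounded continuous $\varphi$ on $\mathbb R^3$,*

$$\lim_{N\to\infty}\lim_{L\to\infty}\mathbb E\int F_t^{N,L}(dP)\,\Big|\frac1N\sum_{j=1}^N\varphi(p_j)-\int\varphi\,df_t\Big|^2=0.\tag{3.2}$$

**Remarks.**

The expectation in (3.2) stands outside the square, so the result is not an effect of averaging over $\eta$. By a diagonal argument, (3.2) holds along some sequence $N(L)\to\infty$, and then for almost every $\eta$ along a subsequence.

We impose no condition on the size or sign of $\phi$. The two-body problem may have bound states.

Since the time is arbitrary, the weak-coupling equation follows as well. Replace $\phi$ by $\lambda\phi$, with $\lambda$ small. By Proposition 3.2, $\delta$ can be taken independent of $\lambda$, and $\lambda^{-2}\sigma_a\to2\pi|\hat\phi(p-p_1)|^2\mu_a$ in total variation, uniformly in $a$. Hence $f_{t/\lambda^2}$ converges to the solution with the golden-rule kernel. For $\eta=0$, that kernel is the one of [BCEP1].

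**Proof.** We first reduce the evolution to a finite product of two-body propagators (Proposition 3.3). We then find the limit of this product as $L\to\infty$ (Propositions 3.4–3.6), and finally analyze it for large $N$ (Propositions 3.7 and 3.8). In Propositions 3.3–3.7, $N$ and $t$ are fixed, $L$ is large, and constants may depend on $N$ and $t$.

**Proposition 3.2 (Two-body scattering).** *There is $\delta\in(0,1)$ such that, for $\|\eta\|<\delta$, the function $\mathcal E_a$ is uniformly convex, and $G_a$ is compact and depends continuously on $(\eta,a)$. Moreover, uniformly in $(\eta,a)$,*

$$\|G_a\|+\|T_a\|\le C,\qquad \sigma_a(\mathbb R^3)=-2\operatorname{Im}T_a(p_1,p_1)\le\bar\nu.\tag{3.3}$$

*Proof.* In the variable $w=p-(p_1+p_2)/2$, the function $\mathcal E_a$ is the sum of $|w|^2$, a constant, and a function of $C^8$ norm at most $2\delta$. For small $\delta$, stationary phase gives

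$$\|1_Be^{-is\mathcal E_a(-i\nabla)}1_B\|\le C(1+s)^{-3/2},$$

uniformly in $(\eta,a)$. The operator $G_a$ is $-i$ times the integral of this propagator over $s>0$, and it is a norm limit of compact operators. The propagator differs from the one with $\eta=0$ by at most $4s\|\eta\|$. Hence $G_a$ is continuous, and it converges to its value at $\eta=0$ as $\delta\to0$, uniformly in $a$.

For $\eta=0$, $G_a$ is unitarily equivalent to $1_B(E+i0+\Delta)^{-1}1_B$ with $E\ge0$. Under (H1), the corresponding operator $1-G_a\phi$ is invertible, uniformly in $E$ (see [RS], [JK]). This persists for small $\delta$. Finally,

$$\operatorname{Im}T_a=T_a^*(\operatorname{Im}G_a)T_a,\qquad \operatorname{Im}G_a=-\pi\int|e_p\rangle\langle e_p|\,\mu_a(dp),$$

which gives (3.3). $\square$

Since the total rate is bounded, Picard iteration gives a unique global solution of (3.1) among probability measures.

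Fix an integer $n\ge t$ and put $\ell=t/n$, $s_r=r\ell$. For a pair of indices $\alpha=(i,j)$, define the *gate*

$$S_\alpha(s,s')=e^{isH_0}e^{-i(s-s')(H_0+V_\alpha)}e^{-is'H_0}.$$

It acts only on particles $i$ and $j$. The $r$-th *step* applies all the gates $S_\alpha(s_{r+1},s_r)$, in the lexicographic order of the pairs. We denote by $\mathcal S_r$ the product of the steps $0,\dots,r-1$, and call it the *circuit*.

**Proposition 3.3 (Reduction to two-body gates).** *There is $\epsilon_n\to0$, independent of $L$ and of $\|\eta\|<\delta$, such that for $r\le n$*

$$\int dP\,f_0^{\otimes N}(P)\,\big\|\big(e^{is_rH_0}U(s_r)-\mathcal S_r\big)|P\rangle\big\|\le\epsilon_n.$$

*Proof.* For operators preserving each $\ell^2(P+\Lambda^N)$, put $\operatorname{Tr}X=\int dP\,\langle P|X|P\rangle$. This is a trace, and we write $\|\cdot\|_1$, $\|\cdot\|_2$ for the associated norms. Let $J=(1+|P|^2)^N$, so that $\|J^{-1}\|_2<\infty$. By conservation of energy and elliptic regularity, $J^mU(s)J^{-m}$ and $J^mS_\alpha J^{-m}$ are bounded for $|m|\le2$, uniformly in $L$, $\eta$ and the times.

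For $\zeta\in C_c^\infty$, let $\zeta_\alpha$ be the periodic pair potential built from $\zeta$. Let $Y$ conserve the momentum of one of the two particles of $\alpha$. Then only one momentum transfer $q$ contributes to each matrix element of $Y\zeta_\alpha$, with weight $L^{-3}\hat\zeta(q)$. Summing the squares, we obtain

$$\|Y\zeta_\alpha J^m\|_2\le CL^{-3/2}\|YJ^m\|_2 .\tag{3.4}$$

The same bound holds for the adjoint, and after conjugating $\zeta_\alpha$ by the free flow.

Choose $\chi\in C_c^\infty$ equal to one on the support of $\phi$, and put $V_\alpha(s)=e^{isH_0}V_\alpha e^{-isH_0}$. Since $V_\alpha=\tau\chi_\alpha\phi_\alpha$ and $\tau L^{-3}=1/N$, the bound (3.4) gives $\|J^{-2}V_\alpha(s)\|_1\le C$. For $S=S_{\alpha'}(s,s_r)$ and $s\in[s_r,s_{r+1}]$, it follows that

$$\|J^{-1}(S-1)\|_2^2=\|J^{-1}(S^*-1)\|_2^2=2\operatorname{Re}\operatorname{Tr}J^{-2}(1-S)\le C\ell .$$

By the Cauchy–Schwarz inequality on the matrix elements,

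$$\|J^{-2}(S-1)J\|_2^2\le\|J^{-1}(S-1)\|_2\,\|J^{-3}(S-1)J^2\|_2\le C\ell^{1/2}.$$

If $\alpha'\ne\alpha$, then $S$ conserves the momentum of a particle of $\alpha$. Applying (3.4) to both factors of $\chi_\alpha\phi_\alpha$, we get

$$\|J^{-2}(S-1)V_\alpha(s)\|_1+\|J^{-2}V_\alpha(s)(S^*-1)\|_1\le C\ell^{1/4}.\tag{3.5}$$

For $s\in[s_r,s_{r+1}]$, put $\mathcal S(s)=\prod_\alpha S_\alpha(s,s_r)\,\mathcal S_r$. Its generator is $\sum_\alpha V_\alpha(s)+R(s)$, where

$$R=\sum_\alpha\big(Y_\alpha V_\alpha(s)Y_\alpha^*-V_\alpha(s)\big)$$

and $Y_\alpha$ is the product of the gates that follow $\alpha$ in the step. We telescope each difference and use

$$SV_\alpha S^*-V_\alpha=(S-1)V_\alpha S^*+V_\alpha(S^*-1).$$

Then (3.5) gives $\|J^{-2}R\|_1\le C\ell^{1/4}$. With $U_I(s)=e^{isH_0}U(s)$, we conclude that

$$\|(U_I-\mathcal S)J^{-1}\|_2^2=2\operatorname{Re}\operatorname{Tr}J^{-2}(1-U_I^*\mathcal S)\le2\int_0^t\|J^{-2}U_I^*R\|_1\,ds\le C\ell^{1/4}.$$

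This proves the claim for bounded, compactly supported $f_0$. The general case follows by approximation in $L^1$. $\square$

We now study the limit $L\to\infty$. At the cost of an arbitrarily small probability, we may assume that $P$ lies in a fixed compact set and that, for a fixed $\kappa>0$,

$$\operatorname{dist}(p_i-p_j,\Lambda)\ge\kappa/L\qquad(i\ne j).\tag{3.6}$$

The dynamics preserves (3.6).

We shall use an elementary property of Gaussian measures. Let $Y,Y_1,Y_2,\dots$ be linear functionals of $\eta$, and let $\gamma$ be a Cameron–Martin function annihilated by $Y_1,Y_2,\dots$. Then

$$\text{the standard deviation of $Y$ given $Y_1,Y_2,\dots$ is at least } |Y(\gamma)|/\|\gamma\|_{CM}.\tag{3.7}$$

Our $\gamma$ will be a polynomial of bounded degree with bounded coefficients, times a fixed cutoff equal to one on all the momenta involved. Its norm is thus bounded. We mention only the polynomial.

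**Proposition 3.4 (The levels of one pair).** *Let $g$ be smooth and compactly supported, with values in a Hilbert space. Let $\theta\in L^2(\mathbb R)$ have a bounded Fourier transform with one-sided limits at zero. Put*

$$X_L=\frac1N\sum_{p\in p_1+\Lambda,\ p\ne p_1}g(p)\,\theta(\tau\mathcal E_a(p)),\qquad X=\int\frac{ds}{2\pi}\,\hat\theta(0\cdot\operatorname{sgn}s)\int\frac{dp}{(2\pi)^3}\,g(p)\,e^{is\mathcal E_a(p)},$$

*where $\hat\theta(0\cdot\operatorname{sgn}s)$ is the limit at zero from the side of $s$. The following hold uniformly for $a$ in a compact subset of $\{p_1\ne p_2\}$, subject to (3.6).*

*(a) The second moment of $X_L$ is at most $C_g(\|\theta\|_2^2+\|\hat\theta\|_\infty^2)$. This remains true if any deterministic function is added to $\eta$.*

*(b) $\limsup_{L\to\infty}\mathbb E\min(1,\|X_L-X\|^2)\le C_g\|\theta\|_2^2$.*

*Proof.* We compute with the unconditioned Gaussian measure. Let $w,w',w_1$ be the points $p,p',p_1$ translated by $-(p_1+p_2)/2$, and put $D(w,w')=|w-w'||w+w'|$. There is a unit vector $e$ with

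$$|(e\cdot w)^2-(e\cdot w')^2|\ge cD(w,w').$$

Apply (3.7) to an even polynomial of this form, and to a product of two of them. We find that $\mathcal E_a(p)$ has standard deviation at least $cD(w,w_1)$. Its standard deviation given $\mathcal E_a(p')$ is at least $cD(w,w_1)D(w,w')$. Hence the covariance matrix $\Sigma$ of $(\mathcal E_a(p),\mathcal E_a(p'))$ satisfies

$$(\det\Sigma)^{-1/2}\le\frac{C}{D(w,w_1)\,D(w',w_1)\,D(w,w')}.\tag{3.8}$$

The right side is locally integrable in $\mathbb R^6$. By (3.6), each of its six linear factors is at least $c/L$ when $p,p',p_1$ are distinct. Its lattice sums are therefore dominated by the corresponding integrals.

In the second moment of $X_L$, the terms with $p=p'$ contribute at most

$$C\sum_p\frac{\|\theta\|_2^2}{\tau D(w,w_1)}\le C\|\theta\|_2^2.$$

For the other terms we write

$$N^{-1}\theta(\tau\mathcal E)=L^{-3}\int\frac{ds}{2\pi}\,\hat\theta(s/\tau)\,e^{is\mathcal E}.$$

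They contribute at most

$$C\|\hat\theta\|_\infty^2\;L^{-6}\sum_{p\ne p'}\iint ds\,ds'\,e^{-\frac12\operatorname{Var}(s\mathcal E_a(p)-s'\mathcal E_a(p'))}.\tag{3.9}$$

The double integral equals $2\pi(\det\Sigma)^{-1/2}$. No bound so far depends on the mean of $\eta$, so (a) follows.

The part of (3.9) with $|s|,|s'|>K$ tends to zero as $K\to\infty$, uniformly in large $L$. Indeed, the pairs with a small linear factor contribute little by (3.8), and $\Sigma$ is uniformly nondegenerate for the other pairs.

Now split the Fourier integral for $X_L$ at $|s|=K$. The part $|s|\le K$ is a Riemann sum, which converges for each $\eta$ to the corresponding part of $X$. The other part has second moment at most $C\|\theta\|_2^2+o_K(1)$. On $\{\|\eta\|<\delta\}$, the tail of $X$ is $o_K(1)$ by stationary phase. This proves (b). $\square$

Two cases will be needed. If $\theta_1\in C_c^\infty$ has integral one, then

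$$\theta(\Omega)=A^{-1}\theta_1\big((\Omega-y)/A\big)\quad\text{gives}\quad X=\int g\,d\mu_a,\qquad\|\theta\|_2^2=O(1/A).\tag{3.10}$$

If $\beta\in C_c^\infty$ is even and equal to one near zero, and $\operatorname{Im}z>0$, then

$$\theta(\Omega)=\frac{1-\beta(\Omega/W)}{z-\Omega}\quad\text{gives}\quad X=-\,\mathrm{p.v.}\!\int\frac{g(p)\,dp}{(2\pi)^3\mathcal E_a(p)}+O(1/W),\qquad\|\theta\|_2^2=O(1/W).\tag{3.11}$$

We next describe the states reached by the circuit. A *line* is a formal object carrying a particle index and a momentum. A *configuration* is an $N$-tuple of lines, one for each particle. We start from $N$ lines with momenta $P$ and iterate the following rule.

Take two lines $u,v$ of a configuration already constructed. If they are not the two outputs of one collision, attach to them, once and for all, a *channel*. Its *root* is $a=(u,v)$, with $p_a=p_u$ and $\Omega_a=0$. Its other *levels*, called *collisions*, are points $b=(p_b,\Omega_b)$. Each collision has two new lines as *outputs*, with the particle indices of $u$ and $v$ and with momenta $p_b$ and $p_u+p_v-p_b$. If $u,v$ are the outputs of a collision, their channel is the one containing that collision. In both cases, replacing $u,v$ by any level of their channel gives a new configuration.

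We choose the collisions in two ways.

- In the *lattice tree*, $p_b$ runs over $p_u+\Lambda$ with $p_b\neq p_u$, and $\Omega_b=\tau\mathcal E_a(p_b)$.
- In the *Poisson tree*, the collisions of each channel form an independent Poisson process of intensity $N\mu_a(dp)\,d\Omega$.

The *$(m,W)$-tree* is obtained after $m$ iterations, keeping only the collisions with $|\Omega_b|\le W$.

The *history* of a configuration is the set of collisions from which its lines descend. By induction, a configuration arises by performing the collisions of its history, each line being an input at most once. Thus a history contains at most one collision from each channel. A move within a channel only adds, removes or replaces that collision.

**Proposition 3.5 (General position).** *Fix $m$ and $W$. Consider the event that the lattice $(m,W)$-tree has more than $1/\rho$ lines, or has two lines whose momenta are closer than $\rho$. Its probability tends to zero as $L\to\infty$ and then $\rho\to0$.*

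*Proof.* A *pattern* is a finite ordered list of collisions, each attached to a root made of two earlier lines. The momentum of each line is a linear form in $P$ and the variables $p_b$, and distinct lines have distinct forms. A *realization* is a lattice choice of the $p_b$ with $|\Omega_b|\le W$, giving distinct momenta to distinct levels of one channel. On $\{\|\eta\|<\delta\}$, all realizations of a pattern lie in a fixed bounded set. We restrict the sums below to this set and use the unconditioned measure.

Call a realization *$\rho$-regular* if $|\sum n_up_u|\ge\rho$ whenever the $n_u$ are integers, $\sum|n_u|\le4$, and the form is not identically zero. The ancestors of any two lines of the $(m,W)$-tree realize one of finitely many patterns. It therefore suffices to prove two facts for each pattern:

1. The expected number of $\rho$-regular realizations is at most $C_\rho$.
2. The probability that some realization is not $\rho$-regular tends to zero, as $L\to\infty$ and then $\rho\to0$.

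We first note an algebraic fact. If $u\ne v$ and $p_u+p_v=p_{u'}+p_{v'}$ identically, then the pairs $\{u,v\}$ and $\{u',v'\}$ are equal, or are levels of the same channel. To see this, take the latest collision $b$ having one of the four lines as an output. The coefficient of $p_b$ must cancel. Either a line appears on both sides, and then the pairs are equal, or one side consists of the two outputs of $b$. In the second case we replace that side by the root of $b$ and use induction.

We prove 1 and 2 by induction on the length of the pattern. The empty pattern is covered by the absolute continuity of the law of $P$. Suppose the realization without its last collision is $\rho_0$-regular, and let $Q$ be the set of its momenta. Let the last collision have root $(u,v)$ and outputs $p$ and $p^*=p_u+p_v-p$. Put

$$D=\max\big(\operatorname{dist}(p,Q),\operatorname{dist}(p^*,Q)\big).$$

We claim that $D\ge c/L$, and that the standard deviation of $\mathcal E_a(p)$, given the earlier energies, is at least $c\min(D,1)$. The constants depend on $\rho_0$.

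If $D$ is bounded below, apply (3.7) to the nonnegative polynomial $\prod_{q\in Q}|x-q|^2$.

If $D$ is small, then $p$ and $p^*$ are close to lines $u'$ and $v'$. By regularity and the algebraic fact, $\{u',v'\}$ is a level of the channel of $(u,v)$. So $u'\ne v'$ and $|p-p_{u'}|=|p^*-p_{v'}|=D$. If $u'$ has the particle index of $u$, then $p-p_{u'}\in\Lambda\setminus\{0\}$. Otherwise (3.6) applies. In both cases $D\ge c/L$. Now apply (3.7) to

$$e\cdot(x-p_{u'})\prod_{q\in Q\setminus\{p_{u'}\}}|x-q|^2,$$

where $e$ is the direction of $p-p_{u'}$. This polynomial is at least $cD$ at $p$, and is $O(D^2)$ at $p^*$. The claim follows.

Given the earlier energies, the probability that $|\tau\mathcal E_a(p)|\le W$ is thus at most $CL^{-3}/\min(D,1)$. Summing over $p$ gives 1.

For 2, a form in which $p$ cancels is a form in the earlier lines, again with $\sum|n_u|\le4$. Hence regularity at scale $\rho\le\rho_0$ can fail only if $p$ is within $\rho$ of one of boundedly many points. The expected number of such realizations is at most $C(\rho_0)(\rho^2+L^{-2})$. We let $L\to\infty$, then $\rho\to0$, then $\rho_0\to0$. $\square$

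In a channel of the lattice tree, the two-body Hamiltonian is $h=\Omega+N^{-1}\langle e_c,\phi e_b\rangle$, where $e_b=e_{p_b}$. For $\operatorname{Im}z\neq0$, its resolvent is

$$\langle c|(z-h)^{-1}|b\rangle=\frac{\delta_{cb}}{z-\Omega_b}+\frac{\langle e_c,\phi(1-M(z)\phi)^{-1}e_b\rangle}{N(z-\Omega_c)(z-\Omega_b)},\tag{3.12}$$

where $M(z)=N^{-1}\sum_b|e_b\rangle\langle e_b|/(z-\Omega_b)$, the sum running over all levels. The gate acts in the channel as $e^{is\Omega}e^{-i(s-s')h}e^{-is'\Omega}$.

In a Poisson channel, possibly with finitely many added levels, we put

$$M(z)=\operatorname{Re}G_a+\lim_{W\to\infty}\frac1N\sum_b\beta(\Omega_b/W)\frac{|e_b\rangle\langle e_b|}{z-\Omega_b}.\tag{3.13}$$

The limit exists in mean square, because the Poisson tail has mean $O(|z|/W)$ and variance $O(1/W)$.

**Proposition 3.6 (Poisson limit).**

*(a) As $L\to\infty$, the lattice $(m,W)$-tree converges in law to the Poisson $(m,W)$-tree, jointly with $(\eta,P)$.*

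*(b) Almost surely, (3.12) and (3.13) define a self-adjoint operator $h$ in each Poisson channel. Hence they define unitary gates and a circuit on the configurations of the Poisson tree.*

*(c) The joint law of $\eta$ and of the momenta after $r$ steps of the circuit converges weakly to the one given by the Poisson circuit.*

*Proof.* We begin with an observation. Let $\mathcal B$ be a random subset of a compact set of momentum configurations. If its expected volume is small, then the lattice $(m,W)$-tree avoids $\mathcal B$ with high probability.

Indeed, by Proposition 3.5 we may restrict attention to configurations whose momenta are $\rho$-separated, for a fixed $\rho$. Call two of them neighbours if they differ by a lattice transfer within one pair and their energies differ by at most $2W$. This relation is symmetric, and lattice translations preserve volume. The set of neighbours of $\mathcal B$ therefore has volume at most $\int_{\mathcal B}\deg$, where $\deg$ counts neighbours. By Proposition 3.4(a) and the Cauchy–Schwarz inequality, its expectation is at most $C(\mathbb E|\mathcal B|)^{1/2}$. We iterate this bound $m$ times.

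(a) Cover a large ball by the cubes of a randomly translated grid of side $\rho/2$. For each cube $c$, choose a Gevrey function $0\le\psi_c\le1$ supported in $c$ and equal to one outside a layer of relative volume $\rho^2$. Let $\xi_c$ be independent variables with a smooth density of scale $A$, supported in $[-A,A]$. Put

$$\eta'=\eta+\tau^{-1}\sum_c\xi_c\psi_c .$$

As $L\to\infty$ we have $\eta'-\eta\to0$. By the Cameron–Martin theorem, the laws of $\eta$ and $\eta'$ become close in total variation. It is therefore enough to prove (a) for the tree of $\eta'$. We take $L\to\infty$, then $\rho\to0$, then $A\to\infty$.

The $(m,W)$-tree of $\eta'$ is contained in the $(m,W+4A)$-tree of $\eta$. By Proposition 3.5, with high probability the lines of the latter lie in different cubes and outside the layers. Condition on $\eta$, $P$ and the grid. Each line $u$ then carries its own independent variable $\xi_u$.

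Explore the tree of $\eta'$ one channel at a time. When the channel of $(u,v)$ is opened, $y=\xi_u+\xi_v$ is already known. A collision $b$ with outputs $u_b,v_b$ has the shifted energy

$$\Omega_b'=\Omega_b+\xi_{u_b}+\xi_{v_b}-y .$$

The variables $\xi_{u_b},\xi_{v_b}$ have not been used before. So the $\Omega'_b$ are conditionally independent, and each falls in $[-W,W]$ with probability $O(1/A)$. Their mean measure is

$$\sum_b\delta_{p_b}\otimes A^{-1}\theta_1\big((\Omega'+y-\Omega_b)/A\big)\,d\Omega',$$

with a fixed smooth probability density $\theta_1$. By (3.10), this measure is weakly close to $N\mu_a\otimes d\Omega'$, except for configurations in a set of small expected volume. A finite net in $y/A$ makes this uniform in $|y|\le2A$.

The initial observation applies to the tree of $\eta'$, with constants independent of $A$, by the last sentence of Proposition 3.4(a). So this tree avoids the exceptional set with high probability. The Poisson approximation for independent rare events, together with the continuity of $\mu_a$, proves (a).

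(b) Define $\Gamma(z)|b\rangle=N^{-1/2}e_b/(z-\Omega_b)$. This operator is almost surely Hilbert–Schmidt, and

$$M(z)-M(z')=(z'-z)\,\Gamma(z)\Gamma(\bar z')^*,\qquad M(\bar z)=M(z)^* .\tag{3.14}$$

The Poisson part of $M(iy)$ has mean $i\operatorname{Im}G_a$ and variance $O(1/y)$. Hence $M(iy)\to G_a$ almost surely along a sequence $y\to\infty$, and $(1-M(iy)\phi)^{-1}$ stays bounded along it.

Suppose $(1-M(z)\phi)x=0$. Then $\langle\phi x,M(z)\phi x\rangle$ is real, and (3.14) gives $\langle e_b,\phi x\rangle=0$ for all $b$. So $x$ solves the same equation at $z=iy$, and $x=0$. Since $M(z)$ is compact, $1-M(z)\phi$ is invertible.

Let $\mathcal G(z)$ be the operator defined by the right side of (3.12). By (3.14), it satisfies the resolvent identity and $\mathcal G(\bar z)=\mathcal G(z)^*$. Since $\|\Gamma(iy)\|\to0$, we also have $iy\,\mathcal G(iy)\to1$ strongly along the sequence. Therefore $\mathcal G(z)$ is the resolvent of a self-adjoint operator.

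(c) We use the following continuity principle. Suppose a sequence of channels converges to a Poisson channel in every bounded energy window, and $M(z)$ converges in norm for $z$ in a countable dense set. By (3.12), the Stieltjes transforms of the spectral measures converge, and so do the matrix elements of $e^{-ish}$. The limit is unitary, so the columns converge in norm.

In view of (a), it remains to control the distant levels of a lattice channel. Since $L^{-3}\sum_p|e_p\rangle\langle e_p|=1$ on $L^2(B)$, the momenta $|p|\ge K$ contribute $O(K^{-2})$ to $M(z)$ in operator norm. The same is true for $G_a$. To the remaining momenta we apply (3.11), with $g(p)$ a smooth cutoff times $|e_p\rangle\langle e_p|$. It shows that

$$\frac1N\sum_b\big(1-\beta(\Omega_b/W')\big)\frac{|e_b\rangle\langle e_b|}{z-\Omega_b}-\operatorname{Re}G_a\to0$$

in probability, as $L\to\infty$ and then $W'\to\infty$. By the initial observation, this holds simultaneously for all channels of the $(m,W)$-tree.

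Thus the trees and their functions $M(z)$ converge jointly in law. By Skorokhod's theorem we may assume almost sure convergence. By Proposition 3.5, any finitely many distinct configurations correspond to distinct basis vectors for large $L$. The continuity principle, applied successively to the finitely many gates, proves (c). $\square$

From now on we fix $\eta$ and work with the Poisson circuit.

**Proposition 3.7 (Averaging over one channel).** *Consider a channel with root $a$, whose levels are a fixed finite set $\mathcal R\ni a$ and a Poisson process as above. Suppose that the gates act in all other channels by contractions which do not depend on the energies of this channel.*

*Take a configuration whose history contains none of the Poisson points. Average its amplitude over these points and all their descendants. The result is its amplitude in the circuit where the Poisson points are erased and $h$ is replaced by the dissipative matrix*

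$$h_{\mathcal R}=\Omega+N^{-1}T_a(p_c,p_b),\qquad b,c\in\mathcal R .\tag{3.15}$$

*Proof.* Let $|\mu|$ be the mass of $\mu_a$. Replace the Poisson process by $Z$ independent points. Their momenta have law $\mu_a/|\mu|$, and their energies have the centered Cauchy law of scale

$$A=Z/(\pi N|\mu|).$$

In (3.13), also replace $\operatorname{Re}G_a$ by $G'=(1+\epsilon_Z)\operatorname{Re}G_a$. By the analytic Fredholm theorem, we can choose real $\epsilon_Z\to0$ so that $1-G'\phi$ is invertible. Then (3.12) is the resolvent of the finite Hermitian matrix

$$h=\Omega+N^{-1}\langle e_c,\phi(1-G'\phi)^{-1}e_b\rangle .$$

As $Z\to\infty$, the points in each bounded window converge in total variation to the Poisson process. We can therefore couple them, together with their descendants. The tail in (3.13) again has mean $O(|z|/W)$ and variance $O(1/W)$. By the continuity principle, the amplitude converges in probability. It is bounded by one, so its mean converges too.

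Fix $Z$. Let $\widehat\Omega$ multiply by $\Omega_b$ each configuration whose history contains one of the $Z$ points $b$, and let it vanish on the other configurations. It commutes with the gates of all other pairs of particles. For the pair to which our channel belongs, write the gate of step $r$ as

$$e^{is_{r+1}\widehat\Omega}\,\widetilde S_r\,e^{-is_r\widehat\Omega}.$$

The operator $\widetilde S_r$ depends on the $Z$ energies only through $e^{-i\ell h}$ in our channel, and through $e^{-i\ell\widehat\Omega}$ in the other channels. The outer factors cancel between consecutive steps, and $\widehat\Omega$ vanishes on the initial and final configurations. Hence the amplitude extends to a bounded analytic function of each $\Omega_b$ in the lower half-plane. By the Poisson integral formula, its Cauchy average is its value at $\Omega_b=-iA$.

At these values, the law of large numbers gives

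$$\frac1N\sum_{b\notin\mathcal R}\frac{|e_b\rangle\langle e_b|}{z+iA}\longrightarrow-i\pi\int|e_p\rangle\langle e_p|\,\mu_a(dp).$$

So $M(z)$ converges to $G_a+N^{-1}\sum_{b\in\mathcal R}|e_b\rangle\langle e_b|/(z-\Omega_b)$. With this limit, (3.12) is the resolvent of $h_{\mathcal R}$. Moreover, for $b\in\mathcal R$, the component of $(z-h)^{-1}|b\rangle$ outside $\mathcal R$ has squared norm $O(Z/A^2)$, which tends to zero.

By the Trotter–Kato theorem, $e^{-i\ell h}|b\rangle-e^{-i\ell h_{\mathcal R}}|b\rangle\to0$ for $b\in\mathcal R$. All the factors in the circuit are contractions, so the claim follows by induction on the gates. $\square$

Let $\pi_r$ be the law of the momenta after $r$ steps of the Poisson circuit, averaged over $P$ and the tree. For a bounded function $\varphi(p_1,\dots,p_k)$ and $i\le k<j$, put

$$\mathcal L_{ij}\varphi=\int\sigma_{(p_i,p_j)}(dp)\,\big[\varphi(p_1,\dots,p,\dots,p_k)-\varphi(p_1,\dots,p_k)\big],$$

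where $p$ replaces $p_i$.

**Proposition 3.8 (The hierarchy).** *There is a constant $C_{k,t}$, nondecreasing in $t$ and independent of $N$, $n$ and $\eta$, such that*

$$\Big|\pi_n(\varphi)-\pi_0(\varphi)-\frac\ell N\sum_{r<n}\sum_{i\le k<j}\pi_r(\mathcal L_{ij}\varphi)\Big|\le C_{k,t}\,\|\varphi\|_\infty\Big(\frac1N+\frac1n\Big).\tag{3.16}$$

*Proof.* Call the particles $1,\dots,k$ *tagged*. A gate, channel or collision is tagged if it involves one of them. In each step, the tagged gates come first. We stop the circuit after $r$ steps.

*A lower bound.* Let $\mathfrak h$ be the set of tagged collisions in a history. We keep only those $\mathfrak h$ which contain no collision between two tagged particles. Let $\mathcal T_{\mathfrak h}$ be the part of the tree consisting of $\mathfrak h$ and of everything that descends from no other tagged collision. All configurations with tagged history $\mathfrak h$ belong to $\mathcal T_{\mathfrak h}$.

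For a Poisson process $\Pi$ of intensity $\lambda$, the Mecke formula [LP] states that

$$E\sum_{b\in\Pi}Y(b,\Pi)=\int\lambda(db)\,E\,Y(b,\Pi\cup\{b\}).$$

We apply it to the collisions of $\mathfrak h$, in an order compatible with descent. The expected sum over $\mathfrak h$ becomes an integral in which these collisions are added to the tree. We write $\int d\mathfrak h$ for the sum over their roots, the integral against $\prod_bN\mu(dp_b)\,d\Omega_b$, and the expectation over $P$ and $\mathcal T_{\mathfrak h}$.

Given $\mathcal T_{\mathfrak h}$, apply Proposition 3.7 successively to its countably many tagged channels. The partially averaged gates are contractions, and they converge strongly on the configurations of $\mathcal T_{\mathfrak h}$. So the conditional mean of an amplitude is given by the following circuit.

- The untagged gates are unchanged.
- In a tagged channel, $h$ is replaced by (3.15), where $\mathcal R$ consists of the root and of the collision of $\mathfrak h$ in that channel, if there is one.

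Let $\bar\Psi_{\mathfrak h}$ be the component of its output with tagged history $\mathfrak h$. Regard a function $\varphi\ge0$ of the momenta as a multiplication operator. Jensen's inequality gives

$$\pi_r(\varphi)\ge\bar\varrho_r(\varphi):=\int d\mathfrak h\,\langle\bar\Psi_{\mathfrak h},\varphi\bar\Psi_{\mathfrak h}\rangle .\tag{3.17}$$

*Removing the returns.* In the averaged circuit, a tagged gate of step $r'$ is an evolution over $s\in[s_{r'},s_{r'+1}]$. We call the gate together with the value of $s$ the *circuit time*. These times are linearly ordered.

The diagonal part of the generator consists of the entries $N^{-1}T_a(p_b,p_b)$, and it generates contractions. At a root it is the same whether or not the channel contains a collision of $\mathfrak h$. The off-diagonal part has two entries for each $b\in\mathfrak h$ with root $a$:

$$N^{-1}T_a(p_b,p_a)\,e^{i\Omega_bs}\quad\text{(creation)},\qquad N^{-1}T_a(p_a,p_b)\,e^{-i\Omega_bs}\quad\text{(return)} .$$

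Expand in these entries. In each term of $\bar\Psi_{\mathfrak h}$, every $b\in\mathfrak h$ is created for the first time at some $s=s_b$. Call the other creations and the returns *additional moves*. Let $\Psi_{\mathfrak h}$ be the sum of the terms with no additional move.

Let $|\mathfrak h|=m$. Index each collision by its tagged particle and by its rank among the collisions of that particle. An additional move is specified by one of at most $km$ indices, a direction, and a value of $s$. Fix a list of $j\ge0$ such moves. Up to a phase, its contribution is

$$\int\prod_{b\in\mathfrak h}ds_b\,e^{i\Omega_bs_b}\ \Xi\big((s_b)_{b\in\mathfrak h}\big),$$

where $\Xi$ does not depend on the energies $\Omega_b$, $b\in\mathfrak h$. By Plancherel's theorem, the integral of the squared norm over these energies is $(2\pi)^m\int\|\Xi\|^2\prod_bds_b$.

Order the first creations by circuit time. The vector $\psi$ just before one of them does not depend on the collision about to be created, except through that time. Let $1_v$ be the projection onto the configurations in which the partner's line is $v$. Summing over $v$ and integrating over $p_b$, we obtain

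$$\sum_v\int N\mu_a(dp_b)\,\frac{2\pi|T_a(p_b,p_a)|^2}{N^2}\,\|1_v\psi\|^2\le\frac{\bar\nu}N\|\psi\|^2 .\tag{3.18}$$

Each additional move has norm at most $C/N$, and all other factors are contractions. The total duration of the tagged gates is at most $kNt$. Applying (3.18) from the last creation to the first, we bound the squared $L^2(d\mathfrak h)$ norm of our contribution by

$$(C/N)^{2j}\,(k\bar\nu t)^m/m!\,.$$

The lists of length $j$ have total measure at most $(2kmt)^j/j!$. Minkowski's inequality now gives

$$\int d\mathfrak h\,\|\bar\Psi_{\mathfrak h}-\Psi_{\mathfrak h}\|^2\le\sum_m\big(e^{2Ckmt/N}-1\big)^2\frac{(k\bar\nu t)^m}{m!}\le\frac{C_{k,t}}{N^2}.\tag{3.19}$$

Put $\varrho_r(\varphi)=\int d\mathfrak h\,\langle\Psi_{\mathfrak h},\varphi\Psi_{\mathfrak h}\rangle$. By (3.19), $\|\bar\varrho_r-\varrho_r\|_{TV}\le C_{k,t}/N$.

*The jump process.* For $j=0$, the Plancherel formula is an exact description of $\varrho_r$. The tagged lines are classical, and the untagged particles carry a vector $\psi$.

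The untagged gates act unitarily on $\psi$. During the gate $(i,j)$, with $i\le k<j$, the vector is damped by the diagonal part. By (3.3), its component $1_v\psi$ loses mass at the rate $\sigma_a(\mathbb R^3)/N$, where $a$ consists of the current line of $i$ and of $v$. If $a$ is a root, exactly this mass reappears in jumps $p_i\to p$, with rate $\sigma_a(dp)/N$. At a jump, $\psi$ is projected by $1_v$ and $v$ is replaced by the new line.

Mass is lost in only two situations: when both particles are tagged, and when $a$ is the output of the last collision of $i$. In one step, the expected number of partners $j$ for which the second situation occurs is at most $1+\bar\nu\ell$, for each $i$. The total loss in one step is therefore at most $C_k\ell/N$. In particular,

$$\varrho_r(1)\ge1-C_{k,t}/N .\tag{3.20}$$

Now let $\varphi$ depend only on $p_1,\dots,p_k$. The untagged gates do not change its mean. During the gate $(i,j)$, its mean changes at the rate $N^{-1}\varrho(\mathcal L_{ij}\varphi)$, apart from the two situations above. During all the tagged gates of one step, the law of the momenta changes by at most $2k\bar\nu\ell$ in total variation. Hence

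$$\Big|\varrho_{r+1}(\varphi)-\varrho_r(\varphi)-\frac\ell N\sum_{i\le k<j}\varrho_r(\mathcal L_{ij}\varphi)\Big|\le C_k\|\varphi\|_\infty\Big(\frac\ell N+\ell^2\Big).\tag{3.21}$$

Finally, $\pi_r$ is a probability measure and $\pi_r\ge\bar\varrho_r$ by (3.17). Together with (3.19) and (3.20), this forces

$$\|\pi_r-\varrho_r\|_{TV}\le C_{k,t}/N .$$

Summing (3.21) over $r$ proves (3.16). $\square$

We can now conclude the proof of Theorem 3.1.

By Proposition 3.3, the joint law of $\eta$ and the true momenta at time $s_r$ is within $2\epsilon_n$, in total variation, of the law given by the circuit. This bound is uniform in $L$. The law given by the circuit converges by Proposition 3.6. Since $n$ is arbitrary, the true joint law converges weakly at every time. Its limit defines $F^N_t$, which is symmetric and satisfies

$$\mathbb E\|F^N_{s_r}-\pi_r\|_{TV}\le2\epsilon_n .\tag{3.22}$$

The law of $\eta$ does not depend on $L$, so the convergence extends from continuous to bounded measurable $\Phi(\eta)$. This proves (i).

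By (3.22) and symmetry, (3.16) is an approximate equation for the marginals of $F^N$. The measures $f_s^{\otimes k}$ satisfy exactly the hierarchy

$$\frac d{ds}f_s^{\otimes k}(\varphi)=\sum_{i\le k}f_s^{\otimes(k+1)}(\mathcal L_{i,k+1}\varphi).$$

Put $d_k^N(t)=\sup_{s\le t}\mathbb E\|F^N_{s,k}-f_s^{\otimes k}\|_{TV}$, which is at most $2$. We subtract the two equations, use $\|\mathcal L_{ij}\varphi\|_\infty\le2\bar\nu\|\varphi\|_\infty$, and let $n\to\infty$. This gives

$$d_k^N(t)\le\frac{C_{k,t}}N+2\bar\nu k\int_0^td_{k+1}^N(s)\,ds .$$

Let $d_k=\limsup_{N\to\infty}d_k^N$. It satisfies the same inequality without the first term. If all the $d_k$ vanish up to a time $t_0$, iteration gives

$$d_k(t)\le2\binom{k+j-1}{j}\big(2\bar\nu(t-t_0)\big)^j\qquad\text{for every } j.$$

The right side tends to zero as $j\to\infty$ when $t-t_0<1/(2\bar\nu)$. Starting from $t_0=0$ and repeating, we obtain $d_k\equiv0$. This proves (ii).

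To prove (iii), expand the square, apply (i), and then apply (ii) with $k=2$. $\square$

We close with some comments.

Theorem 3.1 confirms, in the present regime, the prediction of [BCEP1] about the cross section. It does not settle the problem in the scalings $N=\varepsilon^{-3}$ or $N=\varepsilon^{-2}$ considered there. We have no rate for the growth of $N(L)$, and we do not treat inhomogeneous data or Bose and Fermi statistics.

The genericity of $\eta$ enters only through Propositions 3.4–3.6. For $\eta=0$ one would need a joint form of the Berry–Tabor conjecture [BT] for inhomogeneous quadratic forms. Pair correlation results in this direction are in [Mk] and [KMW]. Poisson laws for lattice points near random curves go back to Sinai [Si] and Major [Ma]. Griffin and Marklof [GM] used a Poisson hypothesis of this type to study one particle in a crystal.

The closest earlier work on the nonlinear problem is that of Benedetto, Castella, Esposito and Pulvirenti. They treated a subseries at low density in [BCEP2], and proved term-by-term convergence at weak coupling in [BCEP3]. The derivations of Erdős, Salmhofer and Yau [ESY] and of Chen and Holmer [CH] rest on hypotheses about the $N$-body solution. Madsen, Nam, Spohn and Tran [MNST] obtained the equilibrium two-point function of a weakly interacting Fermi gas for short kinetic times. The exact cross section was derived for a linear problem, the quantum Lorentz gas, by Eng and Erdős [EE]. Long times were reached for classical particles in [DHM] and for classical waves in [DH].

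Several tools used here are borrowed. The replacement of a Cauchy average by a complex energy is due to Lloyd [Ll]. Its counterpart for Stieltjes transforms of point processes is studied by Aizenman and Warzel [AW], and rank-one perturbations of Poisson spectra appear in [BGS]. Formula (3.12) is Krein's resolvent formula. The observation that opens the proof of Proposition 3.6 is a mass-transport argument, and the final iteration of the hierarchy follows Kac [K].
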